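\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\newtheorem*{Questionx}{Question}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Mo}{\overline{\mathcal M}_0}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\YZ}{YZ}
\DeclareMathOperator{\ord}{ord}

\title[The Growth Exponent]{The Growth Exponent of Rational Curves on K3 Surfaces}
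\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J28, 14N35, 14G17}

\begin{document}

\begin{abstract}
We show that a polarized K3 surface of genus $g$ in characteristic zero contains $\exp(\kappa d+o(d))$ integral rational curves of degree at most $d$, whether or not they are counted with multiplicities. The exponent $\kappa$ is always strictly smaller than the value $2\pi/\sqrt{g-1}$ suggested by the Yau--Zaslow formula, but it is asymptotic to this value as $g\to\infty$, uniformly over all surfaces whose Picard group is generated by the polarization. The proof lifts chains of rational curves from positive characteristic and shows that almost all of their cusps disappear.
\end{abstract}

\maketitle

\section*{Introduction}

Rational curves on a complex K3 surface do not move, and so there are only finitely many of each degree. Let $H$ be an ample class on a K3 surface $X$, and define the genus $g$ by $H^2=2g-2$. We denote by $N(d)$ the number of integral rational curves $C\subset X$ with $C\cdot H\le d$, and by $N^\mu(d)$ the same number when each curve is weighted by its multiplicity in the space of stable maps. The Yau--Zaslow formula \cite{YZ,Be} attaches to a class $\beta$ the number $\YZ(1+\beta^2/2)$, where
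\[
 \sum_{n\ge0}\YZ(n)\,q^n\,=\,\prod_{m\ge1}(1-q^m)^{-24}.
\]
The sum of these numbers over the effective classes of degree at most $d$ is $\exp(\theta d+o(d))$ with $\theta=2\pi/\sqrt{g-1}$. However, they are virtual counts: reducible and non-reduced curves contribute, and a single curve with $r$ ordinary cusps contributes $2^r$. This leads to the following

\begin{Questionx}
Does $N(d)$ have a growth exponent on every K3 surface, and is this exponent equal to $\theta$?
\end{Questionx}

The existence of one rational curve is due to Bogomolov and Mumford \cite{MM}. That $N(d)$ is unbounded was proved by Chen \cite{Ch} for very general surfaces, by Bogomolov and Tschinkel \cite{BT} for elliptic ones, and by Bogomolov, Hassett and Tschinkel \cite{BHT} in genus two and Picard rank one. Li and Liedtke \cite{LL} proved it for odd Picard rank, and Chen, Gounelas and Liedtke \cite{CGL} for all K3 surfaces of characteristic different from $2$ and $3$. These results are qualitative. Our first theorem answers the first half of the question positively and the second half negatively.

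\begin{Theoremx}
For every polarized K3 surface $(X,H)$ of genus $g$ over an algebraically closed field of characteristic zero, the limits
\[
 \kappa(X,H)\,:=\,\lim_{d\to\infty}\frac{\log N(d)}d\,=\,\lim_{d\to\infty}\frac{\log N^\mu(d)}d
\]
exist and agree. There is an absolute constant $c_0>0$ such that
\[
 \frac{c_0}{g}\,\le\,\kappa(X,H)\,<\,\frac{2\pi}{\sqrt{g-1}}\,.
\]
\end{Theoremx}

Thus, integral curves always account for an exponentially small part of the Yau--Zaslow numbers. Nevertheless, the constant $2\pi$ is optimal, and no genericity is needed to approach it.

\begin{Theoremx}
Assume moreover that all curves in $|H|$ are integral, for example that $\Pic(X)=\ZZ H$. If $g\ge2347$, then
\[
 \kappa(X,H)\,\ge\,\frac1{2g-2}\,\log\frac{\YZ(g)}{12g+36}\,.
\]
In particular, with an absolute implied constant,
\[
 \kappa(X,H)\,=\,\frac{2\pi}{\sqrt{g-1}}\left(1-O\Big(\frac{\log g}{\sqrt g}\Big)\right).
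\]
\end{Theoremx}

We follow the method of \cite{BHT} and \cite{LL}, developed further in \cite{CGL}: we build rigid stable maps on a reduction of larger Picard rank and lift them. Such reductions exist by work of Shankar, Shankar, Tang and Tayou \cite{SSTT,Tay}. If a long chain of rational curves is placed between curves whose classes do not lift, then every lift is irreducible. The main difficulty is that on a special surface the chain may have many cusps, so that exponentially many lifts might coincide. We prove an inequality of $abc$ type on $p$-adic discs and annuli, which shows that only boundedly many cusps survive, however long the chain is. This converts multiplicities into distinct curves.

Part of the argument works in positive characteristic, where it refines the second theorem of \cite{LL}.

\begin{Theoremx}
Let $(X,H)$ be a non-supersingular polarized K3 surface of genus $g$ and odd Picard rank over an algebraically closed field of characteristic $p\ge5$. Then $\frac1d\log N(d)$ converges to a number $\kappa$ with $0<\kappa<2\pi/\sqrt{g-1}$.
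\end{Theoremx}

The paper has four sections.

In Section \ref{sec:gen}, we collect the results that we quote, and prove two lemmas on configurations of rational curves.

In Section \ref{sec:trees}, we introduce a class of stable maps, called \emph{trees}, and study their rigidity and their deformations.

In Section \ref{sec:cusps}, we bound the cusps of a lifted chain.

In Section \ref{sec:main}, we prove the three theorems.

\section{Generalities}\label{sec:gen}

Unless stated otherwise, K3 surfaces are projective over an algebraically closed field, and $\deg C=C\cdot H$. A \emph{rational curve} $C$ is integral, with normalization $\nu_C:\PP^1\to C$. A \emph{branch} of $C$ is the germ of $\nu_C$ at a point of $\PP^1$. We write $\delta(b)$ for the $\delta$-invariant of a branch, and $b\cdot b'$ for the intersection number of two branches with the same centre. We denote by $\Mo(X)$ the space of genus zero stable maps, and by $\mu(C)$ its length at $[\nu_C]$. The letter $c$ denotes positive constants, which may change from line to line.

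In any characteristic, every non-zero effective class on a K3 surface is represented by a sum of rational curves \cite[Theorem 1.1]{LL}. We use this freely. A surface that is not uniruled has finitely many rational curves of each degree, and neither these curves nor the Picard group change under extensions of algebraically closed fields.

\begin{Theorem}[Beauville \cite{Be}, Fantechi--G\"ottsche--van Straten \cite{FGS}]\label{thm:yz}
Let $X$ be a K3 surface in characteristic zero.
\begin{enumerate}
\item For a rational curve $C\subset X$, the number $\mu(C)$ is the Euler number of the compactified Jacobian of $C$, and also that of the unibranch curve obtained by separating the branches of $C$.
\item If $L$ is ample and all curves in $|L|$ are integral, then the sum of $\mu(C)$ over the rational curves in $|L|$ is $\YZ(1+L^2/2)$.
\end{enumerate}
\end{Theorem}

The unibranch curve in (1) has arithmetic genus $\sum_b\delta(b)$, and integral curves of given arithmetic genus form a bounded family. Hence $\mu(C)$ is bounded in terms of $\sum_b\delta(b)$. We also need the estimates
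\begin{equation}\label{eq:yz}
 \YZ(n)\le e^{4\pi\sqrt n},\qquad \log\YZ(n)=4\pi\sqrt n-\tfrac{27}4\log n+O(1).
\end{equation}
The first follows from $\prod_m(1-e^{-mt})^{-24}\le e^{4\pi^2/t}$. For the second, see \cite{RZ}.

\begin{Theorem}[Chen--Gounelas--Liedtke {\cite[Theorem A]{CGL}}]\label{thm:cgl}
A K3 surface in characteristic zero contains infinitely many rational curves.
\end{Theorem}

\begin{Theorem}[Shankar--Shankar--Tang--Tayou \cite{SSTT}, Tayou {\cite[Theorem 1.1]{Tay}}]\label{thm:jump}
A K3 surface over a number field has infinitely many places of good reduction at which the geometric Picard rank increases.
\end{Theorem}

The first lemma provides the points along which we will glue curves.

\begin{Lemma}\label{lem:boundary}
Let $X$ be a non-uniruled K3 surface with infinitely many rational curves. There is a finite union $A$ of rational curves, containing the support of an ample divisor, such that
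\[
 s(B)\,:=\,\#\,\nu_B^{-1}(A)\,\ge\,3
\]
for all but finitely many rational curves $B$. In characteristic zero, we also have $s(B)\ge c\deg B$.
\end{Lemma}

\begin{proof}
Let $\rho$ be the Picard rank, and take $\rho+3$ rational curves. The number of monomials of degree at most $n$ in their equations grows like $n^{\rho+3}$. They are sections of $O(n^\rho)$ line bundles, each with $h^0=O(n^2)$. So there is a relation $\sigma_0+\dots+\sigma_l=0$ between non-zero multiples of distinct monomials, in which no proper subsum vanishes. The function $w_1=\sigma_1/\sigma_0$ is not constant. The rational curves on which it is constant (possibly $0$ or $\infty$) have bounded degree, and so are finite in number. We repeat the construction with $\rho+3$ curves on which $w_1$ is not constant, and obtain a second relation and a function $w_2$. It has a zero along a curve whose valuation is trivial on the field generated by $w_1$. Thus, $w_1$ and $w_2$ are algebraically independent.

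Let $A$ contain all curves used so far and the components of an ample sum of rational curves. Discarding finitely many $B$, we may assume that $w_1|_B$ is not constant and that no proper subsum of either relation vanishes on $B$. If $s(B)\le2$, then the ratios $\sigma_i/\sigma_0$ are monomials in a suitable coordinate on $\PP^1$. Terms with the same exponent add up to zero, so all exponents are equal. Then $w_1|_B$ is constant, a contradiction.

In characteristic zero, the theorem of Brownawell and Masser \cite{BM} bounds the degrees of the ratios in such a relation on $\PP^1$ by $\binom l2s(B)$. Hence $\deg(w_1|_B)+\deg(w_2|_B)\le c\,s(B)$. On a blow-up of $X$ resolving $(w_1,w_2)$, the pull-back $M$ of $\OO_{\PP^1\times\PP^1}(1,1)$ is big, so $nM-H$ is effective for some $n$. This gives $\deg B\le nc\,s(B)$ with finitely many exceptions, which we absorb into the constant.
\end{proof}

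Note that $A$ is connected, and that we are free to enlarge it. The second lemma uses the logarithmic Bogomolov--Miyaoka--Yau inequality, as Orevkov \cite{Or} did for plane cuspidal curves, and Chen and Gounelas \cite{CG} did on K3 surfaces.

\begin{Lemma}\label{lem:bmy}
Let $D$ be a connected union of $n$ rational curves on a complex K3 surface, with first Betti number $b_1$.
\begin{enumerate}
\item If $D$ is irreducible and unibranch, then $p_a(D)\le2346$.
\item If $b_1\le1$, then $n$ and the intersection matrix of the components are bounded by an absolute constant.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\widetilde D$ be the reduced total transform of $D$ on the minimal log resolution, and let $K$ be the canonical divisor of this resolution. At the $j$-th centre, let $m_j$ and $\nu_j\ge2$ be the multiplicities of the strict transform and of the reduced total transform. Then
\[
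 K\cdot(K+\widetilde D)=\sum_j(\nu_j-2),\qquad \widetilde D\cdot(K+\widetilde D)=2b_1-2.
\]
Since $K+\widetilde D$ is effective, $(K+\widetilde D)^2$ is at most three times the Euler number $23+b_1-n$ of the complement of $D$, by \cite{Mi}. Therefore
\[
 3n+\sum_j(\nu_j-2)\,\le\,71+b_1 .
\]

In case (1), the first centre over a singular point has $\nu_j=m_j$, the last has $m_j=1$ and $\nu_j=3$, and the others have $\nu_j\ge m_j+1$. So $\sum(m_j-1)\le68$, and $p_a(D)=\sum\binom{m_j}2\le\binom{69}2=2346$.

In case (2), $n$ is bounded, and so are the number and the multiplicities of the centres with $\nu_j\ge3$. Any other centre with $m_j\ge2$ is a double point of $D$ itself. At most $n-1+b_1$ of these are nodes, and each of the remaining ones lies under a centre with $\nu_j\ge3$. Hence $\sum\binom{m_j}2$ is bounded. This sum equals $\sum_ip_a(D_i)+\sum_{i<k}D_i\cdot D_k$, where the $D_i$ are the components of $D$.
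\end{proof}

\section{Trees of rational curves}\label{sec:trees}

In this section we study a variant of the rigid stable maps of \cite[Section 2]{LL}. As there, \emph{rigid} means isolated in $\Mo(X)$, possibly as a non-reduced point.

\begin{Definition}
A genus zero stable map $f:C\to X$ is a \emph{tree} if, for every closed point $z\in C$, the cokernel of $\widehat\OO_{X,f(z)}\to\widehat\OO_{C,z}$ has finite length $\ell(z)$. A \emph{chain} is a tree whose dual graph is a path, together with an orientation of this path. We write $\mu(f)$ for the product of the numbers $\mu(f(\Sigma))$ over the components $\Sigma$ of $C$.
\end{Definition}

Every multiple cover of $\PP^1$ is ramified somewhere. So $f$ is a tree if and only if every component is birational onto its image, and the two components at each node define different branches. Trees have no automorphisms. We have $\ell(z)=\delta(b)$ at a smooth point with branch $b$, and $\ell(z)=\delta(b)+\delta(b')+b\cdot b'-1$ at a node.

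From now on, $O$ denotes a complete discrete valuation ring with algebraically closed residue field.

\begin{Lemma}\label{lem:semi}
If the special fibre of a family of genus zero stable maps over $O$ is a tree, then so is the geometric generic fibre. Moreover, $\sum_x\ell(x)\le\ell(z)$, where $x$ runs over the points that specialize to $z$.
\end{Lemma}

\begin{proof}
The map between the completed local rings of the total spaces at $f(z)$ and $z$ is finite. By Nakayama's lemma, its cokernel is generated by $\ell(z)$ elements over $O$. The geometric generic fibre of this cokernel surjects onto the direct sum of the cokernels at the points $x$.
\end{proof}

The reductions provided by Theorem \ref{thm:jump} may be uniruled. For these, we use a version for branches of results of Tate \cite{Tat} and Ito--Ito--Liedtke \cite{IIL}.

\begin{Lemma}\label{lem:rigid}
A tree on a K3 surface $Y$ is rigid if $Y$ is not uniruled, or if $Y$ has characteristic $p>2$ and $2\ell(z)<p-1$ for all $z$.
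\end{Lemma}

\begin{proof}
Suppose that the tree lies on a curve in $\Mo(Y)$. The generic member is a tree by Lemma \ref{lem:semi}. Only finitely many trees have a given image cycle, so the image of some component moves, and $Y$ is uniruled. Under the second assumption, we obtain an integral curve $T\subset\Mo(Y)$ whose generic point is the normalization $\nu$ of a rational curve, all of whose branches satisfy $2\delta<p-1$.

Let $L$ be a separable closure of the function field of $T$. A non-zero derivation $\partial$ of $L$ over the ground field defines a non-zero section of $\nu^*T_Y/T_{\PP^1}$. Modulo torsion, this sheaf has negative degree. So the section is torsion, and it is non-zero at some ramification point. The branch at this point has multiplicity $2\le m\le\delta+1<p$. The point has multiplicity $m-1<p$ in the ramification divisor, and is therefore defined over $L$. In suitable \'etale coordinates $u,v$ on $Y$, the branch is
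\[
 u=u_0+x^m,\qquad v=\sum_na_nx^n,\qquad u_0,a_n\in L.
\]
That the section is torsion means $\partial u\cdot v_x=u_x\cdot\partial v$, that is, $n\,a_n\,\partial u_0=m\,\partial a_{n-m}$ for all $n$. If $\partial u_0=0$, then $\partial v=0$ and the section vanishes at our point. So $\partial u_0\ne0$. The least $n$ with $m\nmid n$ and $a_n\ne0$ is then divisible by $p$. This gives $2\delta\ge(m-1)(n-1)\ge p-1$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:length}
The length of $\Mo(Y)$ at a rigid tree $f$ is at least $\mu(f)$.
\end{Lemma}

\begin{proof}
Let $f$ have $r$ nodes, and let $P$ be the completed tensor product of the deformation rings of its components. The deformations that preserve all nodes are described over $P$ by $2r$ variables, the positions of the points to be glued, and $2r$ equations, which say that their images agree. The closed fibre has dimension zero, because the two branches at each node are different. So this quotient of the deformation ring of $f$ is finite and free over $P$.
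\end{proof}

The dimension count in the next proof is the one of \cite{BHT}, see also \cite[Section 3.1]{Ben}.

\begin{Proposition}\label{prop:lift}
Let $\cX$ be a smooth projective family of K3 surfaces over $O$ with special fibre $Y$. Let $f$ be a rigid tree on $Y$ whose class $\beta$ extends to $\cX$, and assume $c_1(\beta)\ne0$ in $H^1(Y,\Omega^1_Y)$. Then the local ring of $\Mo(\cX/O)$ at $f$ is finite and free over $O$.
\end{Proposition}

\begin{proof}
Let $S=O[[t_1,\dots,t_{20}]]$ be the deformation ring of $Y$. The locus where $\beta$ extends is given by one equation $h$, see \cite{De}, and $S/h$ is regular of dimension $20$ because $c_1(\beta)\ne0$. Stable maps of genus zero have expected relative dimension $-1$. So the deformation ring $P$ of $f$ over $S$ is a quotient of some $S[[x_1,\dots,x_n]]$ by $n+1$ equations, and $\dim P\ge20$. It is finite over $S$ by rigidity. It is an $S/h$-algebra, since the determinant of the direct image of the structure sheaf extends $\beta$. Thus, $P$ is a complete intersection of dimension $20$, and is therefore free over $S/h$. We conclude by base change along $S/h\to O$.
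\end{proof}

Over $\CC$, the same argument shows that the analytic deformation space of a tree maps finitely onto the hypersurface of the Kuranishi space along which its class stays of type $(1,1)$.

\begin{Corollary}\label{cor:count}
On a complex polarized K3 surface, there are at most $e^{4\pi+\theta\deg\beta}$ trees in a primitive class $\beta$.
\end{Corollary}

\begin{proof}
The trees deform to distinct stable maps on a nearby, possibly non-projective, K3 surface with Picard group $\ZZ\beta$. There, they are normalizations of rational curves of class $\beta$. There is at most one such curve if $\beta^2<0$. If $\beta^2=0$, they are fibres of an elliptic fibration, and there are at most $24$. If $\beta^2>0$, we use Theorem \ref{thm:yz}, the bound \eqref{eq:yz}, and the Hodge index inequality $4\pi\sqrt{\beta^2/2}\le\theta\deg\beta$.
\end{proof}

We end this section with a way of building chains. Let $A$ be a connected union of rational curves, and put $a=\deg A$. The \emph{graph} of $A$ has as vertices the components and the closed points of $A$. Its edges are the branches, each of which joins its curve to its centre. Chains of components of $A$ are the same as paths without backtracking that begin and end at components. For any two points of $A$, we fix a shortest path between them and call it their \emph{connector}. It has degree at most $a$, and it is empty if the points coincide.

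\begin{Definition}
A \emph{block} is a rational curve $B\not\subset A$ with $s(B)\ge3$. For each block we fix three distinct branches $b^-,b^+,b^0$ centred on $A$.
\end{Definition}

To a word $B_1\cdots B_n$ in blocks we associate a chain, by joining the branch $b^+$ of $B_j$ to the branch $b^-$ of $B_{j+1}$ through the connector of their centres. If the connector is empty, the two branches are glued directly; they are different even if $B_j=B_{j+1}$. The chain determines the word.

\section{Cusps of lifted chains}\label{sec:cusps}

In characteristic zero, the derivative of an equigeneric family of curves vanishes on the conductor, and to higher order at a cusp that persists, see \cite{DH}. In this section we prove a substitute for a single lift from characteristic $p$, where there is no parameter with respect to which one could differentiate.

Let $K$ be an algebraically closed non-archimedean valued field with valuation ring $O_K$. We let $U$ be one of the following:
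\begin{itemize}
\item the disc $|x|<1$, with the operator $\nabla=d/dx$;
\item an annulus $|\tau|<|x|<1$ with $0<|\tau|<1$, with $\nabla=x\,d/dx$.
\end{itemize}
The disc has one \emph{end}, the Gauss norm of radius $1$. The annulus has a second one, of radius $|\tau|$, where we use the coordinate $y=\tau/x$. Let $\phi\ne0$ be a Laurent polynomial regular on $U$, or a bounded analytic function on $U$ defined over a discretely valued subfield. If we scale $\phi$ to norm one at an end and reduce, we obtain a Laurent series in $x$ or $y$. We call its order the \emph{order} of $\phi$ at this end. By the theory of Newton polygons, the number $Z(\phi)$ of zeros of $\phi$ in $U$ is the sum of its orders at the ends.

The next lemma is proved by a Wronskian argument, in the manner of the Mason--Stothers theorem.

\begin{Lemma}\label{lem:abc}
Let $R$ be a finitely generated domain of characteristic zero, $F\in R[u,v]$, and $n\ge1$. After inverting a non-zero element of $R$, the following holds for every homomorphism $R\to O_K$. Let $u,v,\phi$ be Laurent polynomials regular on $U$ with exponents in $[-n,n]$, such that
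\[
 |u|\le1,\qquad|\nabla u|=1,\qquad0<|\phi|<1
\]
at each end. Let $Q$ be a monic polynomial of degree at most $n$ with all roots in $U$, such that $Q^2$ divides $F(u,v)-\phi$, and $Q$ divides $F_v(u,v)\nabla u$ and $F_v(u,v)\nabla v$. Then
\[
 \deg Q\,\le\,Z(\phi)+Z(\nabla u).
\]
\end{Lemma}

\begin{proof}
The assertion is a first-order sentence about valued fields with constants from $R$. By Robinson's theorem \cite{Ro}, the theory of algebraically closed, non-trivially valued fields over $R$ in which all non-zero elements of $R$ are units is complete. By the compactness theorem, a sentence of this theory holds as soon as finitely many of these elements are units. So it suffices to treat the field $K$ of Puiseux series in $t$ over an algebraic closure of the fraction field of $R$.

Let $\partial=t\,d/dt$ act on coefficients, and put $E=\partial u\,\nabla\phi-\nabla u\,\partial\phi$. As $\partial$ kills the coefficients of $F$, we have
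\[
 E\,\equiv\,F_v(u,v)\,(\partial u\,\nabla v-\nabla u\,\partial v)\,\equiv\,0\pmod Q .
\]
At the end of radius $1$, let $\lambda\in\QQ_{>0}$ be the $t$-adic valuation of $\phi$. There we have $|\partial u|<1$, $|\nabla\phi|\le|\phi|$ and $|\partial\phi-\lambda\phi|<|\phi|$. So $E$ equals $-\lambda\phi\nabla u$ up to a term of smaller norm. In particular, $E\ne0$, and $E$ has the same order as $\phi\nabla u$. At the second end of an annulus, we argue in the same way with the derivation $\partial+(\partial\tau/\tau)\nabla$, which kills $y$ and gives the same $E$. Hence $\deg Q\le Z(E)=Z(\phi)+Z(\nabla u)$.
\end{proof}

\begin{Lemma}\label{lem:local}
Let $F\in R[[u,v]]$ define a reduced curve germ with $r\in\{1,2\}$ branches and with $\delta$-invariant $\delta$. Assume that equations and parametrizations of the branches are defined over $R$. After inverting a non-zero element of $R$, the following holds for every homomorphism $R\to O$.

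Put $\OO=O[[x]]$ if $r=1$, and $\OO=O[[x,y]]/(xy-\tau)$ with $0<|\tau|<1$ if $r=2$. Let $u,v$ be elements of the maximal ideal of $\OO$ whose reductions parametrize the $r$ branches birationally, and assume $\phi:=F(u,v)\ne0$. Then
\[
 Z(\phi)\,\ge\,2\delta-2(r-1),
\]
and the inequality is strict if the map $(u,v)$ is ramified at a point of $U$.
\end{Lemma}

\begin{proof}
The assertion is trivial for a smooth germ, so let $F$ be singular. After localizing $R$, the ideal $J=(F_u,F_v)$ contains a power of $(u,v)$. By Tougeron's implicit function theorem, adding an element of $(u,v)J^2$ to $F$ amounts to a change of coordinates over $R$. So we may assume that $F$ is a polynomial. After a linear change of coordinates, neither $u$ nor $F_v$ vanishes on a branch. We localize $R$ so that the orders of $u$ and $F_v$ on the branches, and the intersection number of the branches, are the same in every fibre, and so that the orders of $u$ are invertible. The form $du/F_v$ generates the dualizing sheaf, and so its pole orders on the branches add up to $2\delta$. This gives
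\[
 Z(F_v(u,v))-Z(\nabla u)\,=\,2\delta-2(r-1)\,=:\,n_0 .
\]

Let $x_0\in U$ be a ramification point if there is one, and any point otherwise. Let $Q$ be the monic polynomial with the same zeros as $F_v(u,v)$ in $U$, multiplied by $x-x_0$ in the ramified case. Then $Q$ divides $F_v(u,v)\nabla u$ and $F_v(u,v)\nabla v$, and we have to show $\deg Q\le Z(\phi)+Z(\nabla u)$. We may assume $Z(\phi)\le n_0$, and we may replace $O$ by a finite extension.

Write $\phi=\alpha\,x^kP(x)W$, where $\alpha$ is a constant, $P$ is monic of degree $Z(\phi)$ with all roots in $U$, and $W\in\OO^\times$. For $r=1$ we have $k=0$. For $r=2$, let $F=F_1F_2$, and let $i$ be the intersection number of the branches. Each $F_j(u,v)$ has order $i$ at the end belonging to the other branch, and hence order at least $-i$ at its own end. So both orders of $\phi$ lie between $0$ and $n_0$, and $|k|\le n_0$.

Put $w=F_v(u,v)\,(u-u(x_0))$, which is divisible by $Q$ on $U$. The closed fibre of $\OO/w^2$ has length bounded in terms of $F$. So $u,v,W$ are congruent modulo $w^2$ to polynomials $u_1,v_1,W_1$ over $O$, in $x$ or in $x$ and $y$, of degree bounded in terms of $F$. Put $\phi_1=\alpha\,x^kPW_1$. At each end, $\phi_1$ has the same norm and order as $\phi$, and this norm is less than one. Likewise, $\nabla u_1$ has norm one and the same order as $\nabla u$, since $w^2$ has larger order than $u$. Thus, $u_1,v_1,\phi_1$ and $Q$ satisfy the assumptions of Lemma \ref{lem:abc}, with $n$ depending only on $F$.
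\end{proof}

Along a chain, these local inequalities add up to a bound that does not depend on its length.

\begin{Proposition}\label{prop:cusps}
Let $\cS$ be a finite set of rational curves on a K3 surface $X$ in characteristic zero. There are a model $\cX$ of $X$ and of these curves over a finitely generated ring $R$, and a constant $c$, with the following property.

Let $R\to O$ be a homomorphism. Let $f$ be a family of stable maps to $\cX_O$ whose special fibre is a tree, and whose generic fibre is the normalization of a rational curve not in $\cS$. Let $M$ be a connected subcurve of the special fibre that meets the other components in exactly two nodes. Assume that all components in or adjacent to $M$ map to reductions of curves in $\cS$. Then $\sum\delta(b)\le c$, where $b$ runs over the branches of the generic fibre that specialize to points of $M$.
\end{Proposition}

\begin{proof}
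We choose $R$ so that the normalizations of the curves in $\cS$, the singular points of their union, and the branches $b$ at these points, with equations $F_b$, are defined over $R$. After localizing, all fibres have the same configuration of singular points and branches, with the same $\delta$-invariants and intersection numbers. We may also assume that Lemma \ref{lem:local} holds for each of these branches and for each pair of them with the same centre.

Let $\Sigma$ be a component of $M$, mapping to the reduction of $B\in\cS$. We pull back the equation of $B$ by $f$ and divide by a suitable power of a uniformizer. This gives a non-zero rational section of a line bundle of degree $B^2$ on $\Sigma$. For $z\in\Sigma$ with branch $b$, let $o_\Sigma(z)$ be the order of this section at $z$, minus the conductor exponent $2\delta(b)+\sum b\cdot b''$. Here, $b''$ runs over the other branches of $B$ with the same centre. The conductor has degree $2p_a(B)=B^2+2$, and so
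\begin{equation}\label{eq:deg}
 \sum_{z\in\Sigma}o_\Sigma(z)\,=\,-2 .
\end{equation}
Factoring the local equation of $B$, we see that $F_b\circ f$ has order $o_\Sigma(z)+2\delta(b)$ at the end belonging to $(\Sigma,z)$.

If $z$ is not a node, put $o(z)=o_\Sigma(z)$. If $z$ is a node joining two components $\Sigma,\Sigma'$ of $M$, with branches $b,b'$, put $o(z)=o_\Sigma(z)+o_{\Sigma'}(z)+2$. In the two cases we have
\[
 Z(F_b\circ f)=o(z)+2\delta(b),\qquad Z(F_bF_{b'}\circ f)=o(z)+2\delta(b\cup b')-2 .
\]
By Lemma \ref{lem:local}, we get $o(z)\ge0$, and $o(z)\ge1$ if a ramification point of the generic fibre specializes to $z$.

Now let $z$ be one of the two outer nodes, lying on $\Sigma\subseteq M$, with branches $b$ on $\Sigma$ and $b'$ on the other side. Then
\[
 o_\Sigma(z)+2\delta(b)+b\cdot b'\,=\,Z(F_b\circ f)\,\ge\,0,
\]
and so $o_\Sigma(z)\ge-c$. The curve $M$ has one more component than it has inner nodes. Summing \eqref{eq:deg} over its components, we therefore find $\sum o(z)\le2c-2$, where $z$ runs over all points of $M$ except the outer nodes. So the ramification points specialize to a bounded number of points $z\in M$. At each of them $\ell(z)$ is bounded, and Lemma \ref{lem:semi} finishes the proof.
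\end{proof}

\section{The growth exponent}\label{sec:main}

In this section we prove our main results. We first find the curves that force the nodes of a chain to be smoothed.

\begin{Proposition}\label{prop:special}
Let $(X,H)$ be a polarized K3 surface in characteristic zero. Let $\cX$ be a polarized model over a finitely generated ring $R$, over which $\Pic(X)$ is defined. For infinitely many primes $p$, there are an injection $R\to O$ with residue characteristic $p$, and rational curves $D_1,\dots,D_m$, $m\ge2$, on the special fibre $Y$ of $\cX_O$, not necessarily distinct, such that
\begin{enumerate}
\item each $D_i$ is non-zero in $V:=(\Pic(Y)/\Pic(X))\otimes\QQ$,
\item the class of $D_1+\dots+D_m$ lies in $\Pic(X)$, and
\item if $Y$ is uniruled, then $\deg D_i$ and $p_a(D_i)$ are at most $c\sqrt p$, with $c$ independent of $p$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We specialize $R$ to a number field and apply Theorem \ref{thm:jump}. This gives maximal ideals of arbitrarily large residue characteristic at which the Picard rank exceeds that of $X$. Let $O$ dominate the local ring at one of them. The orthogonal complement $\Lambda$ of $\Pic(X)$ in $\Pic(Y)$ is non-zero and negative definite. Let $\xi$ be a shortest non-zero vector of $\Lambda$.

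If $Y$ is uniruled, then it has Picard rank $22$ by \cite{Sh}, and the discriminant group of $\Pic(Y)$ is killed by $p$, see \cite{Ar}. The discriminant group of $\Lambda$ is then killed by $p$ times the discriminant of $\Pic(X)$. So Minkowski's theorem gives $|\xi^2|\le cp$.

Let $n>0$ be minimal with $n^2H^2+\xi^2\ge0$. The classes $nH\pm\xi$ are effective. We write both as sums of effective classes that cannot be decomposed further. Each summand is the class of a rational curve $D$, and we claim that $D^2\le2\deg D$. For $\deg D\le H^2$, this follows from the Hodge index theorem. Otherwise, neither $D-H$ nor $H-D$ is effective, and $(D-H)^2<-2$ by Riemann--Roch. This gives (3). Finally, we discard the summands that vanish in $V$. The remaining list is not empty, and its sum vanishes in $V$. Repeating it a suitable number of times, we obtain (2).
\end{proof}

The following theorem is the key step. Its left hand side is a count with multiplicities, whereas its right hand side counts distinct integral curves.

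\begin{Theorem}\label{thm:transfer}
Let $\cS$ be a finite set of rational curves on a polarized K3 surface in characteristic zero. There is a constant $c$ such that, for all $d$,
\[
 \sum_\gamma\mu(\gamma)\,\le\,c\,N(d+c),
\]
where $\gamma$ runs over the chains of degree at most $d$ with components in $\cS$.
\end{Theorem}

\begin{proof}
Enlarging $\cS$, we may assume that its union is a curve $A$ as in Lemma \ref{lem:boundary}. By Theorem \ref{thm:cgl}, there is a block $B_0$. We take a model as in Proposition \ref{prop:cusps} for $\cS\cup\{B_0\}$. We may assume that $\Pic(X)$ is defined over it, and that for some $n$ the classes $H$ and $nH-B$, $B\in\cS\cup\{B_0\}$, are relatively ample. Then we choose $O$, $Y$ and $D_1,\dots,D_m$ as in Proposition \ref{prop:special}, with $p$ large. Let $\varphi$ be a linear form on $V$ that vanishes on no $D_i$. We order the $D_i$ so that those with $\varphi(D_i)>0$ come first. Then
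\begin{equation}\label{eq:partial}
 \varphi(D_1+\dots+D_j)\,>\,0\qquad\text{for }1\le j<m.
\end{equation}

\emph{Step 1: the tree.} On $Y$, take the chain of the word $B_0^m$. Attach $D_i$ to the branch $b^0$ of the $i$-th copy of $B_0$, through the connector to a point of $D_i\cap A$. Now let $\gamma$ be a chain in $\cS$. Extend it by shortest paths at both ends to a path in the graph of $A$ from the centre of $b^+$ to the centre of $b^-$, and cancel all backtracking. This adds and removes a bounded number of components. Use the resulting path $M$ instead of the connector between the first two copies of $B_0$. Finally, if the total degree is divisible by $p$, insert one more copy of $B_0$ and a connector after $M$. As $p>\deg B_0+a$, we obtain a tree $f_\gamma$ whose degree is prime to $p$.

The class $\beta$ of $f_\gamma$ lies in $\Pic(X)$, and $c_1(\beta)\ne0$ because $p\nmid\beta\cdot H$. We have $\deg f_\gamma\le\deg\gamma+c$. Since lengths do not drop under specialization, we also have $\mu(f_\gamma)\ge\mu(\gamma)/c$. The path $M$ and the two end components of $\gamma$ determine $\gamma$. So the fibres of $\gamma\mapsto f_\gamma$ have bounded size. If $Y$ is uniruled, Proposition \ref{prop:special} shows that $\ell(z)=O(\sqrt p)$ at all points of $f_\gamma$, with a constant independent of $p$ and $\gamma$. In any case, $f_\gamma$ is rigid by Lemma \ref{lem:rigid}, since $p$ is large.

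\emph{Step 2: the lifts are irreducible.} By Proposition \ref{prop:lift} and Lemma \ref{lem:length}, the lifts of $f_\gamma$ to the geometric generic fibre are rigid, and their lengths add up to at least $\mu(f_\gamma)$. They are trees by Lemma \ref{lem:semi}. A node of a lift would specialize to a node that cuts $f_\gamma$ into two parts with classes in $\Pic(X)$. But at each node, one of the two parts is equal in $V$ to some $D_i$ or to one of the sums in \eqref{eq:partial}. So every lift is the normalization of a rational curve $C$. This curve is not in $\cS\cup\{B_0\}$, since its reduction contains $D_1$.

\emph{Step 3: the lifts have bounded multiplicity.} The sum of $\delta(b)$ over the branches of $C$ that specialize to $M$ is bounded by Proposition \ref{prop:cusps}. The sum over the other branches is bounded by Lemma \ref{lem:semi}, because there are only finitely many possibilities for the rest of the tree. Both bounds are independent of $\gamma$. By Theorem \ref{thm:yz}, $\mu(C)$ is bounded as well.

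Thus, $f_\gamma$ has at least $\mu(\gamma)/c$ distinct lifts. Different trees have different lifts, since the space of stable maps is separated. Summing over $\gamma$, we obtain the theorem.
\end{proof}

For the upper bound, we observe that a curve of large degree gives rise to exponentially many trees, all of which contribute to Yau--Zaslow numbers.

\begin{Proposition}\label{prop:upper}
In characteristic zero, $\limsup\frac1d\log N(d)<\theta$.
\end{Proposition}

\begin{proof}
We may work over $\CC$. Let $A$ be any finite union of rational curves that contains the support of an ample divisor, and let $\cB$ be a non-empty finite set of blocks. We claim that
\begin{equation}\label{eq:upper}
 \Xi\,:=\,\sum_{B\in\cB}e^{-\theta(\deg B+a)}\,(1+e^{-\theta a})^{s(B)-2}\,\le\,1 .
\end{equation}
For $A$ as in Lemma \ref{lem:boundary}, this implies that $\sum_Be^{-(\theta-\eta)\deg B}$ converges for some $\eta>0$, and the proposition follows.

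If $X$ has Picard rank one, we deform $(X,H)$ to a nearby surface of larger Picard rank. The components of $A$ and the curves in $\cB$ deform to distinct rational curves. The numbers $s(B)$ do not decrease, since isolated intersections persist. So it suffices to prove \eqref{eq:upper} when the Picard rank is at least two.

Fix $B_0\in\cB$, and consider the chains of the words $B_0B_1\cdots B_n$ in $\cB$. For each $j\ge1$, choose a subset of the $s(B_j)-2$ branches of $B_j$ centred on $A$ other than $b^\pm$. At each chosen branch, attach a component of $A$ as a leaf. The sum of $e^{-\theta\deg}$ over these decorated words is at least $e^{-\theta\deg B_0}\,\Xi^n$. The number of their classes is polynomial in $n$. So, for large $n$, some class $\beta$ is shared by at least $n^{-c}\,\Xi^ne^{\theta\deg\beta}$ decorated words.

Next, we make the class primitive. Choose a finite union $A'\supseteq A$ of rational curves, not containing $B_0$, whose components together with $B_0$ generate $\Pic(X)$. We may prefix any of our trees with a further copy of $B_0$ and a connector. To the branch $b^0$ of this copy we may attach a path without repeated vertices in the graph of $A'$, either empty or ending at a component. These operations can be iterated, and each adds one of finitely many classes $\alpha_i$. Since $A'$ is connected, every component of $A'$ is a difference $\alpha_i-\alpha_j$. It follows that the $\alpha_i$ generate $\Pic(X)$.

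Fix a basis of $\Pic(X)$ and $\varepsilon>0$. For some integer $k\le c\varepsilon n$, all classes $k\sum\alpha_i+v$ with $\|v\|\le\varepsilon n$ are non-negative integral combinations of the $\alpha_i$. For large $n$, we can choose $v$ so that $\beta+k\sum\alpha_i+v$ is primitive: by the prime number theorem we can make the first coordinate a prime up to sign, and then we make the second one prime to it. We attach the corresponding prefix to all decorated words of class $\beta$. Each resulting tree comes from $O(n)$ decorated words, since the word is determined once its first letter is located. Corollary \ref{cor:count} now gives $\Xi^n\le n^{c}e^{c\varepsilon n}$ for large $n$, with $c$ independent of $\varepsilon$. This proves \eqref{eq:upper}.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{Theorem}\label{thm:main}
For a polarized K3 surface of genus $g$ in characteristic zero, $\frac1d\log N(d)$ and $\frac1d\log N^\mu(d)$ converge to the same number $\kappa$, and $c_0/g\le\kappa<\theta$. Moreover, $\sum_C\mu(C)e^{-\kappa\deg C}$ converges.
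\end{Theorem}

\begin{proof}
Put $\kappa=\liminf\frac1d\log N(d)$, so that $\kappa<\theta$ by Proposition \ref{prop:upper}. Let $A$ be as in Lemma \ref{lem:boundary}. Suppose that a finite set $\cB$ of blocks and a number $\lambda>0$ satisfy
\[
 \sum_{B\in\cB}\mu(B)\,e^{-\lambda(\deg B+a)}\,\ge\,1 .
\]
Let $W(d)$ be the sum of $\prod\mu(B_j)$ over all words in $\cB$ with $\sum(\deg B_j+a)\le d$, including the empty word. For large $d$ we have $W(d)\ge\sum_B\mu(B)\,W(d-\deg B-a)$, and so $W(d)\ge c\,e^{\lambda d}$ by induction. Theorem \ref{thm:transfer}, applied to the chains of these words, gives $\lambda\le\kappa$.

Taking two blocks and $\lambda$ small, we find $\kappa>0$. Letting $\lambda$ decrease to $\kappa$, we find that the sum of $\mu(B)e^{-\kappa(\deg B+a)}$ over all blocks is at most one. All but finitely many rational curves are blocks. So the series in the statement converges, and $N(d)\le N^\mu(d)=O(e^{\kappa d})$. Hence both limits exist and are equal to $\kappa$.

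It remains to prove the uniform lower bound, for which we may work over $\CC$. Let $D'$ be a connected union of rational curves with $b_1(D')\ge2$. Such a curve exists: take $A$ together with a block. Using a spanning tree of its graph, we find two closed paths based at a component, each of degree at most $2\deg D'$, that generate a free group of rank two. The positive words of length $n$ in these paths reduce to $2^n$ distinct chains. So Theorem \ref{thm:transfer} gives $\kappa\ge\log2/(2\deg D')$, and it suffices to find $D'$ with $\deg D'\le cH^2$ for an absolute constant $c$.

Let $D$ be the support of a sum of rational curves in $|H|$. If $b_1(D)\ge2$, we take $D'=D$. Otherwise, the intersection matrix of $D$ belongs to a finite list by Lemma \ref{lem:bmy}. So there is an effective divisor $L$ with support $D$ and absolutely bounded coefficients that has positive degree on each component of $D$. It is ample, since $D$ meets every curve. Thus, $(X,L)$ belongs to one of finitely many families of finite type. On the geometric generic fibre over an irreducible subvariety of the base of such a family, some curve $D'$ as above is contained in a member of some $|nL|$. This spreads out to the fibres over a dense open subset. By Noetherian induction, $n$ is absolutely bounded, and $\deg D'\le n\,L\cdot H\le cH^2$.
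\end{proof}

Next, we show that the upper bound is asymptotically attained. Together with \eqref{eq:yz}, the following gives the second theorem of the introduction.

\begin{Theorem}\label{thm:sharp}
Let $(X,H)$ be a polarized K3 surface of genus $g\ge2347$ in characteristic zero, such that all curves in $|H|$ are integral. Then
\[
 e^{(2g-2)\kappa}\,\ge\,\frac{\YZ(g)}{12g+36}\,.
\]
\end{Theorem}

\begin{proof}
We may work over $\CC$. Let $\cS$ be the set of rational curves in $|H|$. Their multiplicities add up to $\YZ(g)$. Put $m=\YZ(g)/(12g+36)$. By Theorem \ref{thm:transfer}, it suffices to show that the chains with $n$ components in $\cS$ satisfy $\sum\mu(\gamma)\ge m^n$.

First, assume that $\mu(B)\ge m$ for some $B\in\cS$. By Lemma \ref{lem:bmy}, the curve $B$ has two branches $b\ne b'$ with the same centre. Take $n$ copies of $B$, and glue $b$ on each copy to $b'$ on the next. This chain has $\mu(\gamma)\ge m^n$.

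Now, assume that $\mu(B)<m$ for all $B\in\cS$. A pencil in $|H|$ becomes a fibration after at most $2g-2$ blow-ups, and its general fibre has genus between $1$ and $g$. Every rational member contributes at least one to the formula for the Euler number of this fibration. So there are at most $24+(2g-2)+4(g-1)=6g+18$ rational members, and their multiplicities add up to at most $\YZ(g)/2$.

Consider a chain whose last component maps to $B$. Let $z\in\PP^1$ be the node on this component, or any point if there is no node. A curve $B'\ne B$ in $|H|$ with $\nu_B^{-1}(B')=\{z\}$ cuts out the divisor $(2g-2)z$ on $\PP^1$. So all such curves lie in one pencil together with $B$. Every $B'\in\cS$ outside this pencil can be appended to the chain at a point other than $z$. Therefore, $\sum\mu(\gamma)$ grows by a factor of at least $\YZ(g)/2\ge m$ with each component.
\end{proof}

Finally, we turn to positive characteristic.

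\begin{Theorem}\label{thm:p}
For a non-supersingular polarized K3 surface of odd Picard rank in characteristic $p\ge5$, the sequence $\frac1d\log N(d)$ converges to a number $\kappa$ with $0<\kappa<\theta$.
\end{Theorem}

\begin{proof}
The surface $X$ is not uniruled, and it has infinitely many rational curves by \cite{LL}. So Lemma \ref{lem:boundary} provides a curve $A$. The map $c_1:\Pic(X)/p\to H^1(X,\Omega^1_X)$ is injective by \cite[Proposition 10.3]{GK}, and $\Pic(X)$ is generated by rational curves. So we may assume that $A$ has a component $E$ with $c_1(E)\ne0$. Suppose that a tree has a smooth point mapping to $A$, on a component whose image is not in $A$. At this point we can attach a shortest path to $E$, either with or without its last component $E$. One of the two resulting trees has $c_1\ne0$. We call it the corrected tree.

We claim that Theorem \ref{thm:transfer} holds with every $\mu(\gamma)$ replaced by $1$. Choose a model over a finitely generated $\FF_p$-algebra, over which $\Pic(X)$ is defined and the configuration $\cS\cup\{B_0\}$ is constant. After localizing, $c_1(E)\ne0$ on all fibres, and no fibre is supersingular \cite{Ar}. A closed fibre $Y$ has even geometric Picard rank by \cite{NO}, and it is not uniruled. So we find $D_1,\dots,D_m$ as in Proposition \ref{prop:special}. We build $f_\gamma$ as in Step 1, without adjusting its degree, and correct it at the branch $b^-$ of the first copy of $B_0$. By Proposition \ref{prop:lift}, the corrected tree lifts. As in Step 2, only nodes of the attached path can persist. So one component of the lift is the normalization of a rational curve, and it specializes to $f_\gamma$ together with a part of this path. This curve determines $\gamma$ up to a bounded number of choices, which proves the claim. The first two paragraphs of the proof of Theorem \ref{thm:main}, without multiplicities, now show that $\frac1d\log N(d)$ has a limit $\kappa\in(0,\infty]$.

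By \cite[Section 4]{LM}, the surface $X$ lifts with its whole Picard group to a K3 surface $X'$ in characteristic zero. For each rational curve $C\not\subset A$, we correct $\nu_C$ and lift it to $X'$. One component of the lift is a rational curve of degree at most $\deg C+a$ whose reduction consists of $C$ and components of $A$. This curve determines $C$. So $\kappa\le\kappa(X',H)<\theta$.
\end{proof}

\begin{Remark}
We comment on what remains open.
\begin{enumerate}
\item We do not compute $\kappa$ exactly for any surface, and we do not know whether it depends only on the lattice $\Pic(X)$ and the class $H$. The constant $c_0$ is not effective.
\item The bound $g\ge2347$ is used only to exclude a unibranch rational curve of very large multiplicity. Theorem \ref{thm:sharp} holds in every genus if $|H|$ contains no unibranch rational curve.
\item Our lower bounds need a specialization of larger Picard rank. They say nothing about K3 surfaces over $\overline\FF_p$.
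\end{enumerate}
\end{Remark}

\end{document}
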